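\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{algo}[theorem]{Algorithm}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\sM{\mathsf{M}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Euler limit without a velocity cutoff]{Convergence of a random batch collision system to the compressible Euler equations without a velocity cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

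\begin{abstract}
We derive the full compressible Euler equations of a monatomic gas, in any dimension $d\ge2$, from particles that move freely and exchange momentum and energy within small random batches of neighbours. The density, the interaction range and the collision rate stay fixed, and only space and time are rescaled. The kinetic energy is $|v|^2/2$, and no velocity cutoff or bound on the cubic moment is assumed. For particles that interact through conservative noise alone, this removes the restriction on large velocities that has accompanied the relative entropy method since [Olla, Varadhan and Yau, Comm.\ Math.\ Phys.\ 155, 1993]. The proof combines a truncation tied to the step size with an $N$-particle entropy weighted by the local temperature. Convergence holds at an algebraic rate for as long as the Euler solution is smooth.
\end{abstract}

\maketitle

\section*{Introduction}

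The compressible Euler equations describe a gas that is locally in thermal equilibrium. Obtaining them from the motion of particles is a basic problem of nonequilibrium statistical mechanics \cite{Spohn}.

We are concerned with the monatomic ideal gas on the unit torus $\T^d$, $d\ge2$. Its density $\rho$, velocity $u$ and temperature $\theta$ satisfy
\begin{equation}\label{euler}
\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad
\rho(\partial_t+u\cdot\nabla)u+\nabla(\rho\theta)=0,\qquad
(\partial_t+u\cdot\nabla)\theta+\tfrac2d\,\theta\,\nabla\cdot u=0.
\end{equation}
The microscopic system consists of $N\asymp L^d$ particles on a torus of side $L$. In each step the particles fly freely for a unit time. Those in the same unit cell are then divided at random into batches of bounded size, and the velocities in each batch $\cC$ are rotated about their mean $\bar V_{\cC}$ by a random rotation $O_{\cC}$:
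\begin{equation}\label{system}
X^i_{m+1}=X^i_m+V^i_m,\qquad
V^i_{m+1}=\bar V_{\cC}+O_{\cC}(V^i_m-\bar V_{\cC}),\quad i\in\cC .
\end{equation}
Mass, momentum and kinetic energy are conserved. The question is whether \eqref{euler} emerges on distances and times of order $L$ as $L\to\infty$.

The standard tool for such limits is Yau's relative entropy method \cite{Yau}. Olla, Varadhan and Yau \cite{OVY} applied it to Hamiltonian particles with a conservative noise. They had to replace $|v|^2/2$ by a kinetic energy with bounded gradient, so their limit is not the classical Euler system. The obstacle is the energy current $|v|^2v/2$. It has no exponential moment under a Maxwellian, and relative entropy therefore gives no bound on its expectation. This is known as the large velocity problem. The ergodic part of \cite{OVY} was extended to local noise in \cite{LO}. In the quantum version \cite{NY}, a bound on large velocities is a hypothesis on the solution. The difficulty does not arise for chains of oscillators \cite{BO}, which have no convective energy current.

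The classical system \eqref{euler} has also been reached through a kinetic equation, by Lachowicz and Pulvirenti \cite{LP} for stochastic collisions and by Deng, Hani and Ma \cite{DHM} for hard spheres. In those limits the number of particles within a mean free path tends to infinity, and colliding particles become independent. In \eqref{system} this number stays of order one, and no kinetic equation intervenes. We know of no earlier unconditional derivation of \eqref{euler} in this regime, for any conservative noise.

Updates of the form \eqref{system} are common in computation. Random pairing within cells is used in direct simulation Monte Carlo \cite{BI}. The rotation rule is due to Malevanets and Kapral \cite{MK}, who derived fluid equations from it formally, and the random shift of the cells used below is due to Ihle and Kroll \cite{IK}. The system is also a spatially local version of the random batch method of Jin, Li and Liu \cite{JLL}. Conservative batches of two have been used for the Landau equation in \cite{DLXY,CHL}.

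Two ingredients are suggested by the work of Guo, He and Li \cite{GHL} on McKean--Vlasov equations. They let the random batches act in the noise, and they truncate superlinear coefficients at a level that grows slowly as the step size $\Delta$ decreases. They treat a nonlinear function of a batch by separating its linear part from a remainder controlled by the batch fluctuation, and a similar splitting appears in Section \ref{sec:batch}. Here $\Delta=1/L$, the superlinear quantity is the energy current, and the truncation level is of order $|\log\Delta|^{1/2}$. The truncation is made in the proof only, and the dynamics is left unchanged.

Two new estimates make the proof work. The first deals with particles above the truncation level. In continuum thermomechanics one avoids the energy flux by multiplying the relative entropy by the reference temperature, an idea of Dafermos \cite{Daf} used for the Euler system by B\v rezina and Feireisl \cite{BF}. We construct an $N$-particle version of this functional. The cubic term is then replaced by a flux of information, and we show that, after a harmless regularization, each fast particle carries information of order $\log L+|v|$ at most. The second estimate deals with particles below the truncation level. It is a quantitative substitute for the ergodic theorem in \cite{OVY}, obtained by averaging a batch functional along the free flow. The two estimates give Theorem \ref{thm:main}. For independent initial particles, it says that the relative entropy per unit volume with respect to the local Maxwellian of \eqref{euler} is at most $L^{-1/12+o(1)}$. Particles with an interaction potential are not covered, and for them the large velocity problem remains open.

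Section \ref{sec:prelim} contains the assumptions and some standard tools. In Section \ref{sec:trunc} we introduce the weighted entropy and treat large velocities. Section \ref{sec:batch} analyses the random batches and proves the convergence theorem. Examples are given in Section \ref{sec:ex}, and two auxiliary lemmas are proved in the appendices.

\section{Mathematical preliminaries}\label{sec:prelim}

Let $L$ be an integer, and set $\Delta=1/L$, $t_m=m\Delta$, $\T_L=(\R/L\Z)^d$ and $E=\T_L\times\R^d$. Points of $E$ are written $z=(x,v)$, and $S(x,v)=(x+v,v)$ is the free flow over one step. We identify a configuration $(Z^i)_{i\le N}$, $Z^i=(X^i,V^i)$, with the point measure $\omega=\sum_i\delta_{Z^i}$, and write $\omega(f)=\sum_if(Z^i)$. The map $S$ acts on configurations particle by particle. Fix a batch size $P\ge2$ and a probability measure $\nu$ on $SO(d)$.

\begin{algo}\label{alg}
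The step from time $m$ to time $m+1$ is as follows. All draws are independent.
\begin{enumerate}
\item Apply $S$ to every particle.
\item Draw a uniform shift $s\in[0,1)^d$ and a uniform permutation $\pi$ of the labels. The cells are the cubes $s+e+[0,1)^d$, $e\in(\Z/L\Z)^d$. In each cell, list the particles in the order $\pi$ and cut the list into consecutive batches of size $P$. The last batch may be smaller.
\item For each batch $\cC$, draw $O_{\cC}$ from $\nu$ and update the velocities by \eqref{system}.
\end{enumerate}
The law of the particles at time $m$ is denoted by $F_m$.
\end{algo}

Given the batches and the rotations, step (3) is an orthogonal map of $\R^{dN}$.

\begin{assumption}\label{ass:nu}
There is $\kappa\in(0,1]$ such that $\nu\ge\kappa\,\nu_0$, where $\nu_0$ is the Haar probability measure on $SO(d)$.
\end{assumption}

\begin{assumption}\label{ass:euler}
$(\rho,u,\theta)\in C^2([0,T]\times\T^d)$ solves \eqref{euler}, and $\rho,\theta>0$.
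\end{assumption}

No smallness is required. Constants $C$ may depend on $d,P,\kappa,T$ and the solution, but not on $L$ or $m$. We write $A\lesssim B$ for $A\le CB$, and $L$ is always taken sufficiently large. Let $\theta_-$ and $\theta_+$ be the minimum and the maximum of $\theta$. The local Maxwellian is
\[
\sM(t,y,v)=\frac{\rho}{(2\pi\theta)^{d/2}}\,e^{-|\xi|^2/2},\qquad
\xi=\frac{v-u}{\sqrt\theta},\qquad M_m(x,v)=\sM(t_m,\Delta x,v),
\]
with the fields evaluated at $(t,y)$. Here and below $\Delta x$ means $x/L$. Our truncation level and averaging length are
\begin{equation}\label{param}
R=\big(\max\{1,64P\theta_+\}\log L\big)^{1/2},\qquad k=\lceil L^{1/6}\rceil .
\end{equation}
Put $c=1/(8\theta_+)$, $\Gamma(v)=e^{-c|v|^2}$ and $R_0=R/(2\sqrt P)$. Then
\begin{equation}\label{gauss}
(1+|v|)^{10}e^{c|v|^2}\,\sM\lesssim\Gamma,\qquad \int_{|v|>R_0}\Gamma\,dv\lesssim L^{-1}.
\end{equation}

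The Euler equations enter only through the next lemma. Its proof is a classical computation, recalled in Appendix \ref{app:gauss}. We write $\Sigma(\xi)=\xi\otimes\xi-|\xi|^2I/d$ and $\xi_*=(v_*-u)/\sqrt\theta$.

\begin{lemma}\label{lem:alg}
The current $j:=\theta\,(\partial_t+v\cdot\nabla_y)\log\sM$ is given by
\begin{equation}\label{current}
j=\theta\,\Sigma(\xi):\nabla u+\tfrac12\sqrt\theta\,(|\xi|^2-d-2)\,\xi\cdot\nabla\theta .
\end{equation}
We have $\int j\,\sM\,dv=0$, and $\iint\sM(1-\log\sM)\,dy\,dv$ is constant in time. The symmetric function
\begin{equation}\label{pair}
\varphi(t,y;v,v_*)=\theta\,\Sigma(\xi-\xi_*):\nabla u+\frac{d\sqrt\theta}{2(d-1)}\,\nabla\theta\cdot\Sigma(\xi-\xi_*)(\xi+\xi_*)
\end{equation}
has mean zero when $v-v_*$ is rotated according to $\nu_0$ with $v+v_*$ fixed. Moreover,
\[
\int\varphi(t,y;v,v_*)\,\sM(t,y,v_*)\,dv_*=\rho\,j(t,y,v).
\]
\end{lemma}

We set $j_m(x,v)=j(t_m,\Delta x,v)$.

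Relative entropy is denoted by $\Ent(\mu|\mu')$. We use its convexity, its chain rule, its decrease under Markov kernels (data processing), and the entropy inequality
\begin{equation}\label{DV}
\int f\,d\mu\le\Ent(\mu|\mu')+\log\int e^f\,d\mu' .
\end{equation}
An \emph{admissible law} is an exchangeable probability density $F$ on $E^N$ with $\E_F\,\omega(|v|^2)<\infty$ and $F\log F\in L^1$. An \emph{intensity} is a positive integrable function $M$ on $E$ such that $|\log M|/(1+|v|^2)$ is bounded. Let $\Pi_M$ be the law of the Poisson process with intensity $M$. For a Borel set $B\subset E$, define $H_B(F|M)$ as the relative entropy of the law of $\omega|_B$ under $F$ with respect to its law under $\Pi_M$. It increases with $B$, and we write $H=H_E$. The formula for the density of one Poisson law with respect to another shows that
\begin{equation}\label{split}
H_B(F|M)=J_B(F)-\E_F\,\omega(\one_B\log M)+\int_BM,
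\end{equation}
where $J_B(F)$ is finite and does not depend on $M$. In particular, $J_E(F)=\int F\log F+\log N!$.

\begin{assumption}\label{ass:init}
$F_0$ is admissible and $H(F_0|M_0)\le L^{d-\alpha}$ for a fixed $\alpha\in(0,1/6]$.
\end{assumption}

For example, take $N=\lfloor\int M_0\rfloor$ independent particles with density $M_0/\int M_0$. Then $H(F_0|M_0)=-\log\Pi_{M_0}(\omega(E)=N)=O(\log L)$, so the assumption holds with $\alpha=1/6$.

We need the following known results. See \cite{MT} for (i), \cite{BLM} for (ii), and \cite{LaP,Bremaud} for (iii), in which the speed $|v|$ plays the role of time.

\begin{lemma}\label{lem:tools}
In (i) and (ii), $\mu'$ is a product of $n$ probability measures and $\mu$ is any probability measure on the same space.
\begin{enumerate}
\item[(i)] (Shearer's inequality.) If $a_I\ge0$ for $I\subset\{1,\dots,n\}$ and $\sum_{I\ni i}a_I\le1$ for every $i$, then the marginals satisfy $\sum_Ia_I\Ent(\mu_I|\mu'_I)\le\Ent(\mu|\mu')$.
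\item[(ii)] (Bounded differences.) If $\Psi$ changes by at most $\beta$ when one coordinate is changed, then $|\int\Psi\,d\mu-\int\Psi\,d\mu'|\le\beta\sqrt{n\Ent(\mu|\mu')/2}$.
\item[(iii)] (Poisson martingales.) Let $\omega,\omega'$ be independent with law $\Pi_M$, and let $\Psi$ be bounded and measurable. Put $\nabla_z\Psi(\omega)=\Psi(\omega+\delta_z)-\Psi(\omega)$ and, for $z=(x,v)$,
\[
U(z,\omega)=\E_{\omega'}\,\nabla_z\Psi\big(\omega|_{\{|v'|<|v|\}}+\omega'|_{\{|v'|\ge|v|\}}\big).
\]
Then $\Psi(\omega)=\E\Psi+\int U(z,\omega)\,(\omega-M)(dz)$ almost surely. If $b(z,\omega)$ is a bounded measurable function of $z$ and $\omega|_{\{|v'|<|v|\}}$, then
\[
\E\exp\Big(\int b\,d(\omega-M)-\int(e^b-1-b)M\Big)=1 .
\]
\end{enumerate}
\end{lemma}

Suppose that each point of $E$ belongs to at most $r$ of the sets $B_1,\dots,B_n$. Applying (i) to the restrictions of $\omega$ to the atoms generated by these sets gives
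\begin{equation}\label{shearer}
\sum_lH_{B_l}(F|M)\le r\,H(F|M).
\end{equation}

Entropy controls moments up to order two, in the following sense.

\begin{lemma}\label{lem:mom}
Let $F$ be admissible, $m\le LT$ and $H=H(F|M_m)$. Then
\begin{equation}\label{tail}
\E_F\,\omega\big(|v|^2\one_{|v|>R_0}\big)\lesssim H+L^{d-1}.
\end{equation}
For every measurable $f$ with $|f|\le1+|v|^2$,
\begin{equation}\label{lln}
\E_F\Big|\omega(f)-\int fM_m\Big|\lesssim H+1+\sqrt{L^d(H+1)} .
\end{equation}
\end{lemma}

\begin{proof}
Under $\Pi_{M_m}$ we have $\log\E e^{\omega(f)}=\int(e^f-1)M_m$. Taking $f=c|v|^2\one_{|v|>R_0}$ and using \eqref{DV} and \eqref{gauss} gives \eqref{tail}. If $|f|\le1+|v|^2$ and $0<\lambda\le c$, the same formula gives
\[
\log\E\, e^{\lambda|\omega(f)-\int fM_m|}\le\log2+C\lambda^2L^d .
\]
Now use \eqref{DV} with $\lambda=\min\{c,((H+1)/L^d)^{1/2}\}$.
\end{proof}

From now on Assumptions \ref{ass:nu}, \ref{ass:euler} and \ref{ass:init} are in force. By \eqref{lln},
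\begin{equation}\label{energy}
N+\E_{F_0}\,\omega(|v|^2)\lesssim L^d .
\end{equation}

\section{A truncated entropy estimate}\label{sec:trunc}

In one step of free flight, $\log\sM$ changes along a particle by about $\Delta j/\theta$, which is cubic in $v$. On the other hand,
\begin{equation}\label{cancel}
-\theta\log\sM=\tfrac12|v|^2-u\cdot v+\Big(\tfrac12|u|^2-\theta\log\frac{\rho}{(2\pi\theta)^{d/2}}\Big).
\end{equation}
The leading term does not depend on $(t,y)$, so this expression changes only by $O(\Delta(1+|v|^2))$. To use this cancellation we must multiply the entropy of $N$ particles by a function of position.

\subsection{The weighted entropy and the regularized system}

For a bounded Borel function $w:E\to(0,\infty)$, define the Choquet integral
\begin{equation}\label{weighted}
\cH(F;w,M)=\int_0^\infty H_{\{w>\lambda\}}(F|M)\,d\lambda .
\end{equation}
It is convex in $F$. Since $H_B$ increases with $B$, for every constant $a>0$ we have
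\begin{equation}\label{mono}
w'\le aw\quad\Longrightarrow\quad\cH(F;w',M)\le a\,\cH(F;w,M).
\end{equation}
By \eqref{split},
\begin{equation}\label{wsplit}
\cH(F;w,M)=\int_0^\infty J_{\{w>\lambda\}}(F)\,d\lambda-\E_F\,\omega(w\log M)+\int wM .
\end{equation}
Our weight at time $m$ is $w_m(x,v)=\theta(t_m,\Delta x)$.

A single particle with very precisely known coordinates can make a large contribution to $J_B$. We exclude this by an auxiliary perturbation. Set
\[
\eta=L^{-2d-4}.
\]
To \emph{perturb} a configuration means to add to each $Z^i$ an independent uniform vector in $[-\eta,\eta]^{2d}$. The \emph{regularized system} is Algorithm \ref{alg} with a perturbation at time zero and at the end of every step. Its successive laws are denoted by
\[
\tilde F_m\ \xrightarrow{\ \text{transport}\ }\ F_m^-\ \xrightarrow{\ \text{collisions}\ }\ F_m^+\ \xrightarrow{\ \text{perturbation}\ }\ \tilde F_{m+1}.
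\]
A perturbation changes the Euclidean norm of $(V^i)_{i\le N}$ by at most $\eta\sqrt{dN}$. Hence \eqref{energy} holds for all these laws when $m\le L(T+1)$. All three operations preserve Lebesgue measure, so they do not increase $\int F\log F$. In particular the laws are admissible. We abbreviate
\[
H_m=H(\tilde F_m|M_m),\qquad\cH_m=\cH(\tilde F_m;w_m,M_m),
\]
and note that $\theta_-H_m\le\cH_m\le\theta_+H_m$.

The next lemma, proved in Appendix \ref{app:coupling}, will let us return to the original system.

\begin{lemma}\label{lem:coupling}
If $f\in C^1(E)$ satisfies $|f|+|\nabla f|\le1+|v|^2$, then for $m\le LT$,
\[
|\E_{F_m}\omega(f)-\E_{\tilde F_m}\omega(f)|\lesssim L^{d-2}.
\]
\end{lemma}

A perturbation also has little effect on the weighted entropy.

\begin{lemma}\label{lem:jitter}
Let $F$ be an admissible law with $\E_F\,\omega(|v|^2)\lesssim L^d$, and let $F^\eta$ be its perturbation. For $m\le LT$,
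\[
\cH(F^\eta;w_m,M_m)\le(1+C\eta)\,\cH(F;w_m,M_m)+C\eta L^d .
\]
\end{lemma}

\begin{proof}
The perturbation maps $\Pi_{M_m}$ to $\Pi_{M^\eta}$, where $M^\eta$ is the convolution of $M_m$ with the uniform law on $[-\eta,\eta]^{2d}$. A particle that ends in $\{w_m>\lambda\}$ starts in $\{w_m+C\eta>\lambda\}$. Data processing and \eqref{mono} therefore give
\[
\cH(F^\eta;w_m,M^\eta)\le\cH(F;w_m+C\eta,M_m)\le(1+C\eta)\,\cH(F;w_m,M_m).
\]
We have $|\log(M^\eta/M_m)|\lesssim\eta(1+|v|^2)$ and $|M^\eta-M_m|\lesssim\eta\Gamma$. By \eqref{wsplit}, replacing $M^\eta$ by $M_m$ on the left costs $O(\eta L^d)$.
\end{proof}

\subsection{Analysis of the transport step}

We first bound the information contained in a region of phase space.

\begin{lemma}\label{lem:info}
Let $F=\tilde F_m$ with $m\le LT$. For Borel sets $B_1,B_2\subset E$,
\[
|J_{B_1}(F)-J_{B_2}(F)|\lesssim\E_F\,\omega\big(|\one_{B_1}-\one_{B_2}|\,(\log L+|v|)\big)+\eta L^d .
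\]
\end{lemma}

\begin{proof}
Comparing both sets with their intersection, it suffices to estimate $J_{B\cup B'}-J_B$ for disjoint $B,B'$. Take the intensity $g=\eta e^{-|v|}$, for which $\int g\lesssim\eta L^d$. By \eqref{split} and the chain rule,
\begin{equation}\label{chain}
J_{B\cup B'}-J_B=G+\E_F\,\omega(\one_{B'}\log g)-\int_{B'}g .
\end{equation}
Here $G$ is the expected relative entropy of the conditional law of $\omega|_{B'}$ given $\omega|_B$, with respect to the Poisson law of intensity $g\one_{B'}$. Since $G\ge0$, the required lower bound follows.

For the upper bound, recall that $F$ is obtained by perturbing a configuration $Z_\circ$. Let $p_i=\P(Z^i\in B'\mid Z_\circ)$ and $\mathcal I=\{i:Z^i\in B'\}$. By convexity, $G$ can only increase if we condition on $Z_\circ$, $\mathcal I$ and $(Z^i)_{i\notin\mathcal I}$, since these determine $\omega|_B$. Under this conditioning the points $Z^i$, $i\in\mathcal I$, are independent, with densities at most $(2\eta)^{-2d}/p_i$. There are at most $N^{|\mathcal I|}$ ways to label them. The density of their configuration with respect to the Poisson law is thus at most
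\[
\exp\Big(\int_{B'}g\Big)\prod_{i\in\mathcal I}\frac{N(2\eta)^{-2d}}{p_i\,g(Z^i)} .
\]
Inserting this in \eqref{chain} gives
\[
J_{B\cup B'}-J_B\le\E\sum_{i=1}^Np_i\log\frac{N(2\eta)^{-2d}}{p_i}.
\]
Now $p\log(1/p)\le p\log(1/\eta)+\eta$ and $\E\sum_ip_i=\E_F\,\omega(B')$. Hence the right side is at most $C\log L\;\E_F\,\omega(B')+N\eta$.
\end{proof}

We can now bound the effect of transport in terms of the truncated current
\[
I_m=\E_{\tilde F_m}\,\omega\big(j_m\one_{|v|\le R}\big).
\]

\begin{proposition}\label{prop:transport}
For $m+1\le LT$,
\[
\cH(F_m^-;w_{m+1},M_{m+1})\le(1+C\Delta R)\,\cH_m+C\Delta\big(|I_m|+L^d/k\big).
\]
\end{proposition}

\begin{proof}
Write $F=\tilde F_m$, $w=w_m$, $M=M_m$, $w'=w_{m+1}\circ S$ and $M'=M_{m+1}\circ S$. Since $S$ is a measure preserving bijection, the left side equals $\cH(F;w',M')$. We have $|w'-w|\lesssim\Delta(1+|v|)$. The truncated weight
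\[
w^R=w\one_{|v|\le R}+w'\one_{|v|>R}
\]
therefore satisfies $w'\le(1+C\Delta R)w^R$. By \eqref{mono} and \eqref{wsplit},
\[
\cH(F;w',M')\le(1+C\Delta R)\,\cH(F;w^R,M')=(1+C\Delta R)(\cH_m+A_1+A_2+A_3),
\]
where
\begin{gather*}
A_1=\int_0^{\theta_+}\big(J_{\{w^R>\lambda\}}(F)-J_{\{w>\lambda\}}(F)\big)\,d\lambda,\\
A_2=\E_F\,\omega(w\log M-w^R\log M'),\qquad A_3=\int(w^RM'-wM).
\end{gather*}

For $A_1$ we use Lemma \ref{lem:info} and the identity $\int|\one_{w^R>\lambda}-\one_{w>\lambda}|\,d\lambda=|w^R-w|$. On $\{|v|>R\}$ we have $\log L\le R^2\le R|v|$. Together with \eqref{tail}, this gives
\[
|A_1|\lesssim\Delta\,\E_F\,\omega\big(\one_{|v|>R}\,|v|(\log L+|v|)\big)+\eta L^d\lesssim\Delta R\,(H_m+L^{d-1}).
\]

In $A_2$, Taylor's formula shows that the function equals $-\Delta j_m+O(\Delta^2R^4)$ on $\{|v|\le R\}$. On $\{|v|>R\}$ it equals $w\log M-w'\log M'$, which is $O(\Delta|v|^2)$ by \eqref{cancel}. Using \eqref{tail} again,
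\[
|A_2|\lesssim\Delta\big(|I_m|+H_m+R^4L^{d-1}\big).
\]

The integrand of $A_3$ is $\Delta j_mM+O(\Delta^2\Gamma)$ on $\{|v|\le R\}$ and $O(\Delta\Gamma)$ elsewhere. Since $\int j_mM\,dv=0$, \eqref{gauss} gives $|A_3|\lesssim\Delta L^{d-1}$. The claim follows because $H_m\lesssim\cH_m$ and $R^4L^{d-1}\lesssim L^d/k$.
\end{proof}

Over $LT$ steps the factors $1+C\Delta R$ multiply to $e^{CR}=L^{o(1)}$. Errors that are a negative power of $L$ per unit volume can therefore be tolerated. A qualitative ergodic theorem would not suffice.

\section{The random batch collisions and the error analysis}\label{sec:batch}

It remains to control the collision step and the current $I_m$. As in \cite{GPV,OVY}, the source of smallness is the entropy production: its total is $O(L^d)$, and it is spread over order $L$ steps.

\subsection{Entropy production in the batches}

For given $(s,\pi)$ the batches are functions of the positions. Let $\cK_{s,\pi}$ be the action of the collision step on laws. Let $\cA_{s,\pi}$ be the same operator with $\nu$ replaced by $\nu_0$. Define
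\[
D_m(s,\pi)=\Ent(F_m^-\,|\,\cA_{s,\pi}F_m^-),\qquad D_m=\E_{s,\pi}D_m(s,\pi).
\]

\begin{lemma}\label{lem:diss}
We have $\sum_{m\le L(T+1)}D_m\lesssim L^d$. Moreover, let $\Psi$ be a bounded measurable function that changes by at most $\beta$ when one particle is changed. Then for all $s,\pi$, and for both $F=F_m^-$ and $F=\cK_{s,\pi}F_m^-$,
\begin{equation}\label{invariance}
\big|\E_F\Psi-\E_{\cA_{s,\pi}F_m^-}\Psi\big|\lesssim\beta\sqrt{L^dD_m(s,\pi)} .
\end{equation}
\end{lemma}

\begin{proof}
Fix $s,\pi$ and drop them from the notation. If a configuration $Z$ has $n$ batches, then $SO(d)^n$ acts on it by \eqref{system} without moving the positions. Let $f=F_m^-/\cA F_m^-$ and $f_Z(O)=f(O\cdot Z)$. For $\cA F_m^-$-almost every $Z$, the function $f_Z$ is a probability density with respect to $\nu_0^{\otimes n}$. By invariance of $\cA F_m^-$,
\[
D_m(s,\pi)=\int\Ent(f_Z\nu_0^{\otimes n}\,|\,\nu_0^{\otimes n})\;\cA F_m^-(dZ).
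\]
The operator $\cK$ acts on the law $f_Z\nu_0^{\otimes n}$ by multiplying each coordinate by an independent rotation of law $\nu$. By Assumption \ref{ass:nu}, each coordinate is independently replaced by a fresh Haar rotation with probability $\kappa$. Otherwise it undergoes a kernel that preserves $\nu_0$. Convexity, data processing and Lemma \ref{lem:tools}(i), applied to the random set of coordinates that are not replaced, show that the entropy is multiplied by at most $1-\kappa$. Hence
\begin{equation}\label{contraction}
\Ent(\cK F_m^-\,|\,\cA F_m^-)\le(1-\kappa)D_m(s,\pi).
\end{equation}

The function $O\mapsto\Psi(O\cdot Z)$ changes by at most $P\beta$ in each of its $n\le N$ coordinates. Apply Lemma \ref{lem:tools}(ii) for each $Z$ and integrate, using Jensen's inequality and \eqref{contraction}. This proves \eqref{invariance}.

Since $\log\cA F_m^-$ is invariant under the rotations, both laws $F$ in the statement satisfy
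\[
\Ent(F\,|\,\cA F_m^-)=\int F\log F-\int\cA F_m^-\log\cA F_m^- .
\]
By \eqref{contraction}, $\cK$ thus lowers $\int F\log F$ by at least $\kappa D_m(s,\pi)$. Averaging over $(s,\pi)$ and perturbing can only lower it further, and transport preserves it. So $\kappa D_m\le J_E(\tilde F_m)-J_E(\tilde F_{m+1})$. Finally, \eqref{split} with $M=M_0$ and the energy bound give $J_E(\tilde F_0)\le J_E(F_0)\le CL^d$ and $J_E(\tilde F_{m+1})\ge-CL^d$. Summing over $m$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:collision}
For $m+1\le LT$, with $w=w_{m+1}$ and $M=M_{m+1}$,
\[
\cH(F_m^+;w,M)\le(1+C\Delta)\,\cH(F_m^-;w,M)+C\Delta\Big(H_m+L^{d-1}+R^2\sqrt{L^dD_m}\Big).
\]
\end{proposition}

\begin{proof}
Fix $s$ and let $F^s=\E_\pi\cK_{s,\pi}F_m^-$. Denote by $[x]$ the centre of the cell containing $x$, and put $w^s(x,v)=w([x],v)$. Then $w^s/w=1+O(\Delta)$. By \eqref{mono} and convexity, it suffices to bound the average over $s$ of
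\begin{equation}\label{colldiff}
\cH(F^s;w^s,M)-\cH(F_m^-;w^s,M).
\end{equation}

Each level set $B=\{w^s>\lambda\}$ is the product of a union of cells with $\R^d$. The collisions act on $\omega|_B$ by a Markov kernel. This kernel preserves the Poisson law of intensity $e^{-|v|^2}\one_B$ and conserves $\omega(|v|^2\one_B)$. Data processing and \eqref{split} give $J_B(F^s)\le J_B(F_m^-)$.

The sum $\omega(w^s\log M([x],v))$ is conserved, because each cell conserves its mass, momentum and energy. By \eqref{wsplit}, the difference \eqref{colldiff} is therefore at most
\[
\E_{F^s}\omega(f)-\E_{F_m^-}\omega(f),\qquad f=w^s\log\frac{M([x],v)}{M(x,v)},\qquad|f|\lesssim\Delta(1+|v|^2).
\]
By \eqref{invariance}, the part $f\one_{|v|\le R}$ contributes $O(\Delta R^2\sqrt{L^dD_m})$ after averaging over $s$ and $\pi$.

Suppose a batch contains a particle with $|v|>R$, before or after the collision. Then its fastest member before the collision has $|v|>R/\sqrt P$ and carries at least a fraction $1/P$ of the batch energy. Transport does not change velocities. Hence, by \eqref{tail} for $\tilde F_m$, the part $f\one_{|v|>R}$ contributes $O(\Delta(H_m+L^{d-1}))$.
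\end{proof}

\subsection{The truncated current}

Fix $m\le LT$. We construct a nonlinear function of the batches whose expectation is small and whose linear part is the current.

Let $\chi:[0,\infty)\to[0,1]$ be a smooth function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For a cell $Q$ with centre $x_Q$, set
\[
\varphi_Q(v,v_*)=\frac{e^{\rho_Q}}{\rho_Q}\,\varphi(t_m,\Delta x_Q;v,v_*)\,\chi\Big(\frac{|v|^2+|v_*|^2}{R^2}\Big),\qquad\rho_Q=\rho(t_m,\Delta x_Q).
\]
Let $\Phi_Q(\omega)=\varphi_Q(v,v_*)$ if $Q$ contains exactly two particles, with velocities $v$ and $v_*$. Otherwise let $\Phi_Q(\omega)=0$. Summing over the cells of the grid with shift $s$, define
\begin{equation}\label{functional}
\Phi_s=\sum_Q\Phi_Q,\qquad\Psi_s=\frac1k\sum_{l=1}^k\Phi_s\circ S^{lk}.
\end{equation}
In a single cell the nonlinear part of $\Phi_Q$ is as large as its linear part. It becomes small only in the time average $\Psi_s$. This is the averaging in time on which random batch methods rest \cite{JLL,GHL}. It is also a quantitative form of the tendency of free flow to produce Poisson statistics \cite{ES}.

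\begin{lemma}\label{lem:small}
We have
\[
\Big|\int_{[0,1)^d}\E_{\tilde F_m}\Psi_s\,ds\Big|\lesssim1+R^3\sum_{r=m}^{m+k^2-1}\sqrt{L^dD_r}.
\]
\end{lemma}

\begin{proof}
Let $\bar\Phi=\int\Phi_s\,ds$. Changing one particle affects at most two cells. Hence $\Phi_s$ and every $\bar\Phi\circ S^n$ satisfy the hypothesis of Lemma \ref{lem:diss} with $\beta=CR^3$.

The function $\bar\Phi$ is also $CR^3$-Lipschitz in each particle. Indeed, $\varphi_Q$ is $CR^2$-Lipschitz, and a displacement of length $a$ changes the cell of a particle only for a set of shifts of measure at most $da$. So a perturbation changes $\bar\Phi\circ S^{n-1}$ by $O(R^3n\eta N)$. Applying \eqref{invariance} to both laws, we obtain for $n\ge2$
\[
\E_{\tilde F_r}[\bar\Phi\circ S^n]=\E_{F_r^-}[\bar\Phi\circ S^{n-1}]
=\E_{\tilde F_{r+1}}[\bar\Phi\circ S^{n-1}]+O\big(R^3\sqrt{L^dD_r}+R^3n\eta N\big).
\]

A cell with exactly two particles forms one batch, and the cutoff in $\varphi_Q$ is invariant under its rotation. By Lemma \ref{lem:alg}, $\Phi_s$ has mean zero under $\cA_{s,\pi}F_r^-$. Hence \eqref{invariance} also gives
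\[
\E_{\tilde F_r}[\bar\Phi\circ S]=\E_{s,\pi}\E_{F_r^-}\Phi_s=O\big(R^3\sqrt{L^dD_r}\big).
\]
Start with $r=m$ and $n=lk\le k^2$, iterate the first relation, and finish with the second. The perturbation errors add up to $O(R^3k^4\eta N)=O(1)$.
\end{proof}

Now fix $s$ and write $M=M_m$ and $\Pi=\Pi_M$. We apply Lemma \ref{lem:tools}(iii) to $\Psi_s$ and split the integrand as $U=\Lambda+b$, where $\Lambda(z)=\E_\Pi\nabla_z\Psi_s$ is deterministic:
\begin{equation}\label{expansion}
\Psi_s=\E_\Pi\Psi_s+\int\Lambda\,d(\omega-M)+\int b\,d(\omega-M).
\end{equation}
Since $H_m<\infty$, this identity also holds almost surely under $\tilde F_m$. The next two lemmas treat the linear part and the remainder. Their bounds are uniform in $s$.

\begin{lemma}\label{lem:linear}
We have $|\E_\Pi\Psi_s|\lesssim L^d/k$ and
\[
\Big|\E_{\tilde F_m}\int\Lambda\,d(\omega-M)-I_m\Big|\lesssim RH_m+L^d/k .
\]
\end{lemma}

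\begin{proof}
Let $1\le n\le k^2$. Under $\Pi$, the velocities of the particles of $S^n\omega$ in a cell $Q$ form a Poisson process with intensity
\[
\mu(v)=\int_QM(x-nv,v)\,dx=M(x_Q,v)+O(\Delta k^2\,\Gamma(v)).
\]
Its total mass is $|\mu|=\rho_Q+O(\Delta k^2)$. Note that $R^4\Delta k^2\lesssim1/k$. By Lemma \ref{lem:alg}, the integral of $\varphi$ against $\sM\otimes\sM$ vanishes, and by \eqref{gauss} the cutoff changes this integral by $O(1/L)$. Therefore
\[
\E_\Pi[\Phi_Q\circ S^n]=\tfrac12e^{-|\mu|}\iint\varphi_Q(v,v_*)\mu(v)\mu(v_*)\,dv\,dv_*=O(1/k).
\]
Summing over the $L^d$ cells proves the first claim.

Adding a particle $z=(x,v)$ affects only the cell $Q$ that contains $x+nv$. Thus
\[
\E_\Pi\nabla_z(\Phi_s\circ S^n)=e^{-|\mu|}\int\varphi_Q(v,v_*)\mu(v_*)\,dv_*-\E_\Pi[\Phi_Q\circ S^n].
\]
The integral is always $O(R^3)$, and it vanishes when $|v|>R$. If $|v|\le R/2$, the cutoff equals one for $|v_*|\le R/2$, and $|x_Q-x|\lesssim k^2R$. In that case Lemma \ref{lem:alg} and \eqref{gauss} show that the right side is $j_m(x_Q,v)+O(1/k)=j_m(x,v)+O(1/k)$. Averaging over $n=lk$, we conclude that
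\[
|\Lambda-j_m\one_{|v|\le R}|\lesssim1/k+R|v|^2\one_{|v|>R/2}.
\]
With \eqref{gauss} and $\int j_mM\,dv=0$, this gives $|\int\Lambda M|\lesssim L^d/k$. With \eqref{tail}, it gives $|\E_{\tilde F_m}\omega(\Lambda)-I_m|\lesssim RH_m+L^d/k$.
\end{proof}

\begin{lemma}\label{lem:remainder}
We have
\[
\Big|\E_{\tilde F_m}\int b\,d(\omega-M)\Big|\lesssim RH_m+L^d/k .
\]
\end{lemma}

\begin{proof}
Write $F=\tilde F_m$ and $H_B=H_B(F|M)$. By \eqref{functional}, $b=k^{-1}\sum_{l=1}^kg_l$, where $g_l$ is the integrand $U$ associated with $\Phi_s\circ S^{lk}$, minus its mean. For $z=(x,v)$, the variable $g_l(z,\cdot)$ has mean zero under $\Pi$. It depends only on the restriction of $\omega$ to
\[
B_l(z)=\{(x',v'):\ |v'|<|v|,\ \ x'+lkv'\text{ and }x+lkv\text{ lie in the same cell}\}.
\]
Also, $|\Phi_Q|$ is bounded both by $CR^3$ and by $C(1+\max|v'|^3)$, the maximum being over the particles in $Q$. In the definition of $U$ the particles taken from $\omega$ are slower than $z$. For the particles of $\omega'$ that land in the cell, the expectation of $\sum|v'|^3$ is bounded. Hence
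\begin{equation}\label{bbound}
|g_l(z,\omega)|\le\beta(v):=C\min\{1+|v|,R\}^3\lesssim R(1+|v|^2).
\end{equation}
This is the reason for revealing the particles in order of speed.

\emph{Step 1: the second moment.} We claim that for $|v|\le R$,
\begin{equation}\label{second}
\int_{\T_L}\E_F\,b(x,v,\omega)^2\,dx\lesssim\beta(v)^2\,(H_m+L^d/k).
\end{equation}
Suppose $(x',v')\in B_l(z)\cap B_{l'}(z)$ with $l\ne l'$. Then $(l-l')k(v'-v)$ is within distance $2\sqrt d$ of $L\Z^d$. Its length is at most $2k^2R<L/2$, so $|v'-v|\le2\sqrt d/k$. Put
\[
B_l^\circ(z)=B_l(z)\cap\{|v'-v|\le2\sqrt d/k\},\qquad B(z)=\bigcup_{l=1}^kB_l(z).
\]
The sets $B_l\setminus B_l^\circ$ are disjoint, and $\int_{B_l^\circ}M\lesssim k^{-d}$.

Let $g_l'$ be $g_l$ evaluated at the restriction of $\omega$ to $B_l\setminus B_l^\circ$. Then $g_l'=g_l$ unless $\omega(B_l^\circ)>0$. In particular $|\E_\Pi g_l'|\lesssim\beta k^{-d}$. With $Y=k^{-1}\sum_l(g_l'-\E_\Pi g_l')$, it follows that
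\[
b^2\lesssim Y^2+\beta^2k^{-2d}+\frac{\beta^2}k\sum_{l=1}^k\one_{\omega(B_l^\circ)>0}.
\]
Under $\Pi$ the $g_l'$ are independent and bounded by $\beta$. Hoeffding's lemma gives $\E_\Pi\exp(kY^2/(4\beta^2))\le\sqrt2$. Applying \eqref{DV} to the restricted configurations, we get
\[
\E_FY^2\lesssim\frac{\beta^2}k\,(H_{B(z)}+1),\qquad\P_F\big(\omega(B_l^\circ)>0\big)\le H_{B_l^\circ(z)}+Ck^{-d}.
\]

Now let $z$ run through the translates $z_e=(x+e,v)$, $e\in(\Z/L\Z)^d$. For each $l$ the sets $B_l(z_e)$ are disjoint, because they correspond to different cells. So every point of $E$ lies in at most $k$ of the sets $B(z_e)$. By \eqref{shearer},
\[
\sum_eH_{B(z_e)}\le kH_m,\qquad\sum_eH_{B_l^\circ(z_e)}\le H_m .
\]
Thus $\sum_e\E_F\,b(z_e,\omega)^2\lesssim\beta^2(H_m+L^d/k)$. Integrating over $x\in[0,1)^d$ proves \eqref{second}.

\emph{Step 2: the entropy inequality.} By \eqref{bbound} there is a constant $c_0>0$ such that $|\lambda b|\le c(1+|v|^2)$ for $\lambda=\pm c_0/R$. Apply \eqref{DV} to the exponential in Lemma \ref{lem:tools}(iii), with $\lambda b$ in place of $b$. This gives
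\begin{align*}
\lambda\,\E_F\int b\,d(\omega-M)&\le H_m+\E_F\int(e^{\lambda b}-1-\lambda b)M\\
&\le H_m+C\lambda^2\int\E_F[b^2]\,e^{c|v|^2}M .
\end{align*}
By \eqref{second} and \eqref{gauss}, the part of the last integral over $\{|v|\le R\}$ is $O(H_m+L^d/k)$. By \eqref{bbound} and \eqref{gauss}, the rest is $O(L^{d-1})$. Dividing by $|\lambda|$ and using both signs proves the lemma.
\end{proof}

Take expectations in \eqref{expansion} and integrate over $s$. Lemmas \ref{lem:small}--\ref{lem:remainder} then yield the following bound.

\begin{proposition}\label{prop:current}
For $m\le LT$,
\[
|I_m|\lesssim RH_m+\frac{L^d}k+R^3\sum_{r=m}^{m+k^2-1}\sqrt{L^dD_r}.
\]
\end{proposition}

\subsection{Convergence to the Euler equations}

We can now prove the main result. It concerns the original system, with no truncation and no perturbation.

\begin{theorem}[Euler limit without a velocity cutoff]\label{thm:main}
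Let $d\ge2$ and $P\ge2$, and let Assumptions \ref{ass:nu}, \ref{ass:euler} and \ref{ass:init} hold. Let $F_m$ be the law of the particles generated by Algorithm \ref{alg}. There is a constant $C$, independent of $L$, such that for all sufficiently large $L$,
\begin{equation}\label{main}
\max_{0\le m\le LT}\ \frac1{L^d}\,H(F_m|M_m)\le e^{C\sqrt{\log L}}\,L^{-\alpha/2}.
\end{equation}
\end{theorem}

\begin{proof}
We begin with the regularized system. Combining Propositions \ref{prop:transport}, \ref{prop:collision} and \ref{prop:current} with Lemma \ref{lem:jitter}, we obtain for $m+1\le LT$
\[
\cH_{m+1}\le(1+C\Delta R)\,\cH_m+C\Delta\Big(\frac{L^d}k+R^3\sum_{r=m}^{m+k^2-1}\sqrt{L^dD_r}\Big).
\]
By Lemma \ref{lem:diss} and the Cauchy--Schwarz inequality,
\[
\Delta\sum_{m\le LT}\ \sum_{r=m}^{m+k^2-1}\sqrt{L^dD_r}\le\Delta k^2\sum_{r\le L(T+1)}\sqrt{L^dD_r}\lesssim k^2L^{d-1/2}\lesssim L^{d-1/6}.
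\]
Lemma \ref{lem:jitter} and Assumption \ref{ass:init} give $\cH_0\lesssim L^{d-\alpha}$. Since $\alpha\le1/6$, the discrete Gr\"onwall inequality yields
\begin{equation}\label{regularized}
\max_{m\le LT}H_m\le e^{CR}L^{d-\alpha}.
\end{equation}

We return to the original system. Let $q_m=-\log M_m$, so that $|q_m|+|\nabla q_m|\lesssim1+|v|^2$, and set
\[
\varepsilon_m=\E_{F_m}\omega(q_m)-\int q_mM_m .
\]
Lemma \ref{lem:coupling}, \eqref{lln} and \eqref{regularized} imply $|\varepsilon_m|\le e^{CR}L^{d-\alpha/2}$ for all $m\le LT$. By Lemma \ref{lem:alg}, $\int(1+q_m)M_m$ does not depend on $m$. Hence \eqref{split} gives
\[
H(F_m|M_m)-H(F_0|M_0)=J_E(F_m)-J_E(F_0)+\varepsilon_m-\varepsilon_0 .
\]
The dynamics preserves Lebesgue measure, so $J_E(F_m)\le J_E(F_0)$. Since $R\lesssim\sqrt{\log L}$, this proves \eqref{main}.
\end{proof}

Together with \eqref{lln}, the theorem gives a law of large numbers.

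\begin{corollary}\label{cor}
Under the same assumptions, for every measurable $f$ on $\T^d\times\R^d$ with $|f|\le1+|v|^2$,
\[
\max_{0\le m\le LT}\E\Big|\frac1{L^d}\sum_{i=1}^Nf\Big(\frac{X^i_m}L,V^i_m\Big)-\iint f(y,v)\,\sM(t_m,y,v)\,dy\,dv\Big|\le e^{C\sqrt{\log L}}\,L^{-\alpha/4}.
\]
In particular, the empirical densities of mass, momentum and energy converge weakly, in probability, to $\rho$, $\rho u$ and $\frac12\rho(|u|^2+d\theta)$.
\end{corollary}

\subsection{Discussion of the scope}

The theorem covers every time interval on which the Euler solution is smooth and has no vacuum. It says nothing after the first shock. We do not claim that the exponents are sharp. The value $1/6$ comes from balancing the averaging error $1/k$ against the error $k^2L^{-1/2}$ made by neglecting collisions for $k^2$ steps.

The absence of an interaction potential is used in three ways. The local equilibria are Poisson processes. The motion between collisions acts on each particle separately, which is used in Proposition \ref{prop:transport} and Lemmas \ref{lem:small}--\ref{lem:remainder}. Finally, the collisions are orthogonal maps, so small perturbations grow only polynomially in Lemma \ref{lem:coupling}. Each of these would need a substitute in the Hamiltonian setting of \cite{OVY}. The bound on the batch size is used in Lemma \ref{lem:diss} and Proposition \ref{prop:collision}. The original rule of \cite{MK}, in which a whole cell is rotated however many particles it contains, is therefore not covered.

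\section{Examples}\label{sec:ex}

In both examples, Theorem \ref{thm:main} applies with $\alpha=1/6$ when $N=\lfloor\int M_0\rfloor$ initial particles are sampled independently from the normalized local Maxwellian.

\begin{example}[Binary collisions]
Take $P=2$ and $\nu=\kappa\nu_0+(1-\kappa)\delta_I$. The particles of each cell are paired at random, and each pair undergoes an isotropic elastic collision with probability $\kappa$. This is a scheme of Nanbu--Babovsky type \cite{BI} with constant collision probability. It converges to \eqref{euler} for every $\kappa>0$ and every fixed mean number of particles per cell, however small.
\end{example}

\begin{example}[Interaction in the diffusion coefficient]
Let $E_1,\dots,E_{d(d-1)/2}$ be an orthonormal basis of the antisymmetric matrices, and let $\sigma>0$. In the collision step, solve for a unit time, in each batch $\cC$, the Stratonovich system
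\[
dV^i=\sigma\sum_a\Big(\frac1{|\cC|}\sum_{i'\in\cC}E_a(V^i-V^{i'})\Big)\circ dW^a_{\cC},\qquad i\in\cC,
\]
where the $W^a_{\cC}$ are independent Brownian motions. As in \cite{GHL}, the diffusion coefficient is a batch average. Here the members of a batch share their noise, which makes the system conservative. The solution has the form \eqref{system}, where $O_{\cC}$ is a Brownian motion on $SO(d)$ at a positive time. Its density is continuous and strictly positive, so Assumption \ref{ass:nu} holds. For $P=2$ the relative velocity performs a spherical Brownian motion, as in the scheme of \cite{DLXY} for Maxwell molecules.
\end{example}

\appendix

\section{Proof of Lemma \ref{lem:alg}}\label{app:gauss}

Let $\mathcal D=\partial_t+v\cdot\nabla_y=\partial_t+u\cdot\nabla+\sqrt\theta\,\xi\cdot\nabla$. Then
\[
\mathcal D\log\sM=\frac{\mathcal D\rho}\rho+\frac{|\xi|^2-d}2\,\frac{\mathcal D\theta}\theta+\frac{\xi\cdot\mathcal Du}{\sqrt\theta}.
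\]
By \eqref{euler},
\begin{gather*}
\frac{\mathcal D\rho}\rho=-\nabla\cdot u+\sqrt\theta\,\frac{\xi\cdot\nabla\rho}\rho,\qquad
\frac{\mathcal D\theta}\theta=-\frac2d\nabla\cdot u+\frac{\xi\cdot\nabla\theta}{\sqrt\theta},\\
\mathcal Du=-\nabla\theta-\theta\frac{\nabla\rho}\rho+\sqrt\theta\,(\xi\cdot\nabla)u .
\end{gather*}
Substitution gives \eqref{current}. Both terms of \eqref{current} have mean zero on every sphere $|\xi|=\mathrm{const}$, and $\sM$ is constant on these spheres. Hence $\int j\sM\,dv=0$ and
\[
\frac d{dt}\iint\sM(1-\log\sM)\,dy\,dv=-\iint\frac j\theta\,\sM\log\sM\,dy\,dv=0 .
\]

The average of $\Sigma(O\zeta)$ over $O\in SO(d)$ vanishes for every $\zeta\in\R^d$. So $\varphi$ has mean zero under rotations of $v-v_*$. Finally, let $\xi_*$ be a standard Gaussian vector. Then $\E\,\Sigma(\xi-\xi_*)=\Sigma(\xi)$, and
\begin{align*}
\E\,\Sigma(\xi-\xi_*)(\xi+\xi_*)
&=\E\Big[(|\xi|^2-|\xi_*|^2)(\xi-\xi_*)-\frac1d|\xi-\xi_*|^2(\xi+\xi_*)\Big]\\
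&=(|\xi|^2-d)\,\xi-\frac1d(|\xi|^2+d-2)\,\xi
=\frac{d-1}d(|\xi|^2-d-2)\,\xi .
\end{align*}
Inserting these in \eqref{pair} gives the last assertion.\qed

\section{Proof of Lemma \ref{lem:coupling}}\label{app:coupling}

Run the original system $(X,V)$ and the regularized system $(\tilde X,\tilde V)$ from the same configuration, before the initial perturbation. Use the same shifts and permutations. In each step draw one rotation for each label, and let a batch use the rotation of its smallest label. Say that the coupling \emph{fails} at the first step in which $X^i$ and $\tilde X^i$ lie in different cells after transport, for some $i$.

Before failure the two systems have the same batches, so their velocity vectors in $\R^{dN}$ undergo the same orthogonal maps. Therefore $|V_m-\tilde V_m|\le(m+1)\eta\sqrt{dN}$. Summing over the steps, we see that up to time $LT$, and up to the transport part of the failing step, corresponding particles are within distance
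\[
CL^2\eta\sqrt N\lesssim L^{-2-3d/2}
\]
of each other in $E$. The new shift is independent of the past. It separates two points at distance $a$ with probability at most $da$. Hence, conditionally on the initial configuration, the probability of failure by time $LT$ is at most $CLN\,L^{-2-3d/2}\lesssim L^{-2}$.

Whether or not the coupling fails, $|V_m|=|V_0|$ and $|\tilde V_m|\le|V_0|+1$. So the two values of $\omega(f)$ always differ by $O(N+|V_0|^2)$. Without failure they differ by $O(L^{-2}(N+|V_0|^2))$. Taking expectations and using \eqref{energy} proves the lemma.\qed

\end{document}
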